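\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ri}{relint}
\DeclareMathOperator{\GL}{GL}

\title[Toric manifolds with large Picard number]{Universality of complete non-singular toric varieties\\ with large Picard number}
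\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Choi, Jang, and Vall\'ee classified the complete non-singular toric varieties with Picard number four by finitely many linear families.
We prove a universality theorem for the same problem with arbitrary Picard number.
For every $n\geq5$ and every system of Diophantine equations, we construct an $(n-1)$-dimensional seed whose complete non-singular fans correspond, with a constant finite multiplicity, to the integer solutions of the system.
The seed supports a characteristic map even when there is no solution.
Consequently, fanlikeness is undecidable for each $n\geq 5$, the number of fanlike seeds is not a computable function of the Picard number, and for every large Picard number the fans over the seeds do not form finitely many polynomial families.
\end{abstract}
\maketitle

\section{Introduction}
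A \emph{toric manifold} is a complete non-singular toric variety.
If it has complex dimension~$n$ and Picard number~$p$, then its fan is recorded by an $(n-1)$-dimensional PL~sphere $K$ with $n+p$ vertices, together with a vector of $\Z^n$ for each vertex.
The spheres that occur are called \emph{fanlike}, and not every sphere is fanlike~\cite{GKS}.
A classification of toric manifolds therefore has two parts: finding the fanlike spheres, and describing the fans over each of them.

This was done for $p=2$ by Kleinschmidt~\cite{Kleinschmidt} and for $p=3$ by Batyrev~\cite{Batyrev}.
Choi and Park \cite{CP1,CP2} reduced the problem for any $p$ to the \emph{seeds}, the spheres that are not simplicial wedges, and proved that only finitely many seeds with Picard number~$p$ support a characteristic map.
Building on this reduction and on the enumeration in~\cite{CJV1}, Choi, Jang, and Vall\'ee~\cite{CJV2} settled the case $p=4$.
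Their answer has the following form.
\begin{itemize}
\item There are $59$ fanlike seeds with $p=4$. A computed list of $15$ forbidden links decides whether a sphere with $p\leq4$ that supports a characteristic map is fanlike.
\item The fans over each fanlike seed are given by finitely many matrices whose entries are affine-linear in free integer parameters.
\end{itemize}
Choi and Vall\'ee~\cite{CV} have since enumerated the candidate seeds for $n=p=5$.
As there are finitely many candidates for each $p$, one is led to ask:
\emph{Does a classification of this form exist for every Picard number?}

In this paper, we show that it does not, and we identify what takes its place.
Theorem~\ref{thm:main} states that for every $n\geq5$ and every set $S\subset\Z^d$ defined by integer polynomial equations, one can construct an $(n-1)$-dimensional seed $K$, a non-empty finite set $T$, and a polynomial bijection
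$$
S\times T\ \longrightarrow\ \{\text{complete non-singular fans over }K\}/\GL_n(\Z).
$$
The coordinates of a solution can be read off from the wall relations of its fan.
Moreover, $K$ always supports a characteristic map, so it passes the test by which candidates are selected in \cite{CJV1,CV}.

Both parts of the classification are affected.
No algorithm recognizes the fanlike $4$-spheres, and neither the number of fanlike seeds nor the list of forbidden links can be computed from~$p$; see Propositions~\ref{prop:undecidable} and~\ref{prop:lists}.
For every large~$p$, some seed supports infinitely many fans but no infinite polynomial family of them, and over some other seed it is undecidable which wall relations occur; see Propositions~\ref{prop:Pell} and~\ref{prop:re}.
Our method does not cover $n\leq4$, and we make no claim about projective fans.

The statement is modeled on the universality theorems of Mn\"ev~\cite{Mnev} and Richter-Gebert~\cite{RG} for real realization spaces.
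Related results are those of Sturmfels~\cite{Sturmfels} on realizability over $\mathbb Q$ and of Katz and Payne~\cite{KP} on tropical fans.
In our setting the sphere prescribes no linear dependence directly, and the cones must be unimodular and must not overlap, however large the solution is.
Section~\ref{sec:force} shows that linear relations can nevertheless be forced by the sphere.
It uses the connection between characteristic maps modulo~$2$ and graph colorings, which goes back to Davis and Januszkiewicz~\cite{DJ} and was developed by Ayzenberg~\cite{Ayzenberg}.
Section~\ref{sec:maps} performs arithmetic with piecewise linear shears, of the kind familiar from mutations~\cite{ACGK}.
The two constructions are combined in Section~\ref{sec:main}.

\section{Fan-giving maps and their wall numbers}
Let $K$ be an $(n-1)$-dimensional PL~sphere with $n+p$ vertices; $p$ is its \emph{Picard number}.
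A \emph{characteristic map} assigns a vector $\lambda_v\in\Z^n$ to each vertex $v$ so that the vectors $\lambda_\sigma$ of each facet~$\sigma$ form a basis of $\Z^n$.
It is \emph{fan-giving} if the cones $\pos(\lambda_\sigma)$, $\sigma\in K$, form a complete fan with underlying complex~$K$.
We write $\cX(K)$ for the set of fan-giving maps over $K$ modulo the action of $\GL_n(\Z)$, that is, up to D-J equivalence.
A \emph{seed} is a PL~sphere that is not a simplicial wedge.
A wedge has two vertices such that every facet contains one of them.
Hence a sphere with three pairwise disjoint facets is a seed.

A \emph{wall} is a face $F$ with $n-1$ vertices, or the cone that it spans.
If $F\cup\{x\}$ and $F\cup\{y\}$ are the two facets containing~$F$ and $\lambda$ is fan-giving, then
$$
\lambda_x+\lambda_y=\sum_{v\in F}c_{F,v}(\lambda)\,\lambda_v
$$
for unique integers $c_{F,v}(\lambda)$.
We call them the \emph{wall numbers}.
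They depend only on the class of~$\lambda$.

We use the following known facts.
See \cite{Oda} for (1) and (2), \cite[Theorem~11.1.9]{CLS} for (3), and \cite{EI,Rohrer} for (4).

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item If $\lambda$ is fan-giving over $K$ and $\sigma\in K$, then $\lambda$ modulo the span of $\lambda_\sigma$ is fan-giving over the link of~$\sigma$.
\item For a fan-giving map over a quadrilateral, the vectors of some pair of opposite vertices add up to zero. Over a pentagon, the cyclic sequence of wall numbers is $(1,1,a+1,0,-a)$ for some $a\in\Z$.
\item Every rational fan has a non-singular refinement containing all of its non-singular cones.
\item Every rational fan is a subfan of a complete rational fan.
\end{enumerate}
\end{proposition}

From now on, $n\geq5$.
Fans are finite and, unless otherwise stated, non-singular, but they need not be complete.
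The \emph{vertices} of a fan $\Delta$ are its primitive ray vectors, $K(\Delta)$ is its underlying complex, and $|\Delta|$ is its support.
A basis always means a lattice basis.
All polyhedral cones and chosen points are rational.

\section{Subcomplexes forcing linear relations}\label{sec:force}
A \emph{realization} of a fan $\Delta$ in $\R^n$ is a fan-giving map $\lambda$ over any $(n-1)$-sphere that contains $K(\Delta)$ as a subcomplex.
We say that $\Delta$ \emph{forces} a statement if the statement holds for all realizations.
Enlarging $\Delta$ preserves whatever it forces.

A \emph{domain} is a non-empty connected open set $\Omega\subset\R^n\setminus\{0\}$ whose complement is a finite union of polyhedral cones.
Each point of $\overline\Omega$ lies in the closure of a convex subdomain, and any two convex subdomains are joined by a finite chain of overlapping ones.
An \emph{extension of $\Delta$ in~$\Omega$} is a fan containing $\Delta$ in which each new cone has a new vertex and has its relative interior in~$\Omega$.

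A convex domain $U$ satisfies $U+\overline U\subset U$.
It contains a basis: complete a primitive vector $u\in U$ to a basis, and add large multiples of $u$ to the other members.
The reduction of this basis modulo~$2$ can be any prescribed basis of $(\Z/2)^n$, since adding one member to another keeps it in~$U$.

\begin{lemma}\label{lem:sieve}
Let $U$ be a convex domain and $k\leq2^n$.
Let $c,a_1,\dots,a_k,v_1,\dots,v_k\in\Z^n$, where each $v_i$ is primitive and $c+a_i\not\equiv0,v_i\pmod2$.
Then, outside any given finite union of hyperplanes, there is $t\equiv c\pmod2$ such that, for all $i$, $t+a_i\in U$ and $\{t+a_i,v_i\}$ is part of a basis.
\end{lemma}
\begin{proof}
Fix a closed Euclidean ball $B\subset U$, and consider the lattice points $t\equiv c$ in $NB$ as $N\to\infty$.
For large $N$, they all satisfy $t+a_i\in U$.
Discard the $O(N^{n-1})$ points on the given hyperplanes or on the lines $\R v_i-a_i$.
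We need that $t+a_i$ is not a multiple of $v_i$ modulo any prime~$q$.
This holds for $q=2$.
For a fixed odd $q$, it fails for a limiting proportion at most $kq^{1-n}$ of the points.
The proportion is also $O(q^{1-n})$ uniformly in $q$ and $N$, because failure means that the image of $t+a_i$ in $\Z^n/\Z v_i$ is a non-zero vector of size $O(N)$ divisible by~$q$.
The lemma follows from $2^n\sum_{q\geq3}q^{1-n}\leq32\sum_{m\geq3}m^{-4}<1$.
\end{proof}

When $k\leq4$, a suitable $c$ always exists, and we do not mention it.

\begin{lemma}\label{lem:parity}
Let $\Omega$ be a domain disjoint from $|\Delta|$.
Some extension of $\Delta$ in $\Omega$ forces $\det\lambda_\beta$ to be odd for every basis $\beta$ that consists of vertices of $\Delta$ in $\overline\Omega$.
\end{lemma}
\begin{proof}
For each such $\beta$, choose a basis $\beta'\equiv\beta\pmod2$ in a convex subdomain of $\Omega$, these subdomains being pairwise disjoint.
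Add the cones $\pos(\beta')$ and their faces.
The rest of $\Omega$ is a domain~$\Omega'$.
Since $\det\lambda_{\beta'}=\pm1$, it suffices to force $\lambda_v\equiv\lambda_{v'}\pmod 2$ for given vertices $v\equiv v'$ in $\overline{\Omega'}$, using only cones of dimension at most~$2$.
By inserting isolated vertices of the same parity along a chain of convex subdomains, we may assume that $v,v'\in\overline U$ for a convex subdomain $U\subset\Omega'$.

For each of the $2^n-2$ non-zero classes modulo $2$ other than that of $v$, add in turn a vertex $t\in U$ of this class.
Join it by $2$-cones to $v$, to $v'$, and to the previous vertices of this series.
By Lemma~\ref{lem:sieve}, we can make these cones non-singular and choose $t$ outside the span of any three vertices already present.
As $U$ meets only cones of dimension at most $2$, the result is a fan.
In any realization, adjacent vertices have distinct non-zero classes modulo~$2$.
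The new vertices use $2^n-2$ classes, so $\lambda_v$ and $\lambda_{v'}$ both belong to the remaining one.
\end{proof}

The next lemma converts parity conditions into an exact equation.

\begin{lemma}\label{lem:add}
Suppose that $x$, $y$, and $z=x+y$ are vertices of $\Delta$, and that $\pos(x,z),\pos(z,y)\in\Delta$.
Let $U$ be a convex domain disjoint from $|\Delta|$ with $x,y\in\overline U$.
Then some extension of $\Delta$ in $U$ forces $\lambda_x+\lambda_y=\lambda_z$.
\end{lemma}
\begin{proof}
The image of $U$ in $\R^n/\spn(x,y)$ contains a basis.
Lifting it and adding large multiples of~$z$, we find $\rho=\{r_1,\dots,r_{n-2}\}\subset U$ such that $\rho\cup\{x,y\}$ is a basis.
Put $r=\sum r_i$.
For a large integer~$N$, the vectors
$$
x'=Nr-x,\qquad y'=Nr-y,\qquad s_i=x-r_i+N(r-r_i)
$$
lie in $U$.
Let $\rho_i=(\rho\setminus\{r_i\})\cup\{s_i\}$, and let $\Gamma$ consist of the faces of the cones spanned by
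\begin{itemize}
\item $\rho$ and two consecutive members of the cycle $x,z,y,x',y'$;
\item $\rho_i\cup\{x,z\}$ or $\rho_i\cup\{z,y\}$, for $1\leq i\leq n-2$.
\end{itemize}
These cones are non-singular.
Those of the first kind form a fan, since modulo $\rho$ the cycle is $(1,0),(1,1),(0,1),(-1,0),(0,-1)$.
The two cones containing $s_i$ subdivide $\pos(\rho_i\cup\{x,y\})$.
In the basis $\rho\cup\{x,y\}$, a point of one of our cones has a negative $r_i$-coordinate exactly when $s_i$ occurs in it with a positive coefficient.
It follows that $\Gamma$ is a fan.
So is $\Delta\cup\Gamma$, because $|\Gamma|\setminus\pos(x,y)\subset U$.

The complex $K(\Gamma)$ is contractible, being obtained from the star of $\rho$ by attaching cones over contractible subcomplexes.
On the unit sphere, it meets the contractible complement of $U$ in an arc.
By Alexander duality, $\Omega=U\setminus|\Gamma|$ is connected.
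Every vertex of $\Gamma$ lies on a wall contained in only one maximal cone of $\Gamma$, and therefore lies in $\overline\Omega$.
Extend $\Delta\cup\Gamma$ in $\Omega$ by Lemma~\ref{lem:parity}, and let $\lambda$ be a realization of the result.

The link of $\{z\}\cup\rho\setminus\{r_i\}$ in the ambient sphere is a circle, so it is the quadrilateral $x,r_i,y,s_i$.
Since $\rho\cup\{z,s_i\}$ is a basis, its determinant under $\lambda$ is odd.
Thus $\lambda_{r_i}+\lambda_{s_i}$ does not vanish in the projected fan.
By Proposition~\ref{prop:known}, $\lambda_x+\lambda_y$ lies in the span of $\lambda_z$ and the $\lambda_{r_j}$ with $j\neq i$.
This holds for every $i$, so $\lambda_x+\lambda_y=c\lambda_z$ for an integer $c$.

The link of $\rho$ is the pentagon $x,z,y,x',y'$.
Its wall numbers at $x$, $z$, and $y$ are, up to sign, the determinants under $\lambda$ of the bases $\rho\cup\{y',z\}$, $\rho\cup\{x,y\}$, and $\rho\cup\{z,x'\}$.
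Hence they are odd.
If three cyclically consecutive terms of $(1,1,a+1,0,-a)$ are odd, then the middle one is~$1$.
Therefore $c=1$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\Omega$ be a domain disjoint from $|\Delta|$, and let $V\subset\overline\Omega$ be a set of vertices of $\Delta$ containing a basis.
Some extension of $\Delta$ in $\Omega$ forces $\lambda|_V$ to be the restriction of a homomorphism $\Z^n\to\Z^n$.
\end{lemma}
\begin{proof}
We first reduce to relations with three terms.
Let $G$ be the abelian group with a generator $[v]$ for each $v\in V$ and each primitive $v\in\Omega$, and with the relation $[a]+[b]=[c]$ whenever $a+b=c$ and $a,b,c$ lie in the closure of one convex subdomain.
For a convex subdomain $U$ and $v\in\Z^n$, put
$$
g_U(v)=[t+v]-[t],
$$
where $t$ and $t+v$ are primitive vectors in $U$.
Such a $t$ exists by Lemma~\ref{lem:sieve}.
If $t'$ is another choice, take $s$ such that $s$, $s+v$, $s-t$, and $s-t'$ are primitive vectors in $U$.
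Then both choices give $[s+v]-[s]$, so $g_U$ is well defined.
Taking $t$, $t+v$, and $t+v+v'$ primitive shows that $g_U$ is additive.
Also, $g_U(v)=[v]$ for each generator with $v\in\overline U$.
Overlapping subdomains share a basis, so all $g_U$ coincide.
Thus every integer linear relation among the elements of $V$ holds in~$G$.
These relations form a finitely generated group.
Hence it suffices to force $\lambda_a+\lambda_b=\lambda_c$ for finitely many defining relations of $G$, after adding the vectors involved as vertices.

For each of these relations in turn, use Lemma~\ref{lem:sieve} to choose $t$ in its convex subdomain such that $\{t,a\}$, $\{t+a,b\}$, and $\{t,c\}$ are parts of bases, and $t$ is outside the span of any four vertices already present.
Add the $2$-cones along the three paths
\begin{equation}\label{eq:paths}
(t,\ t+a,\ a),\qquad(t+a,\ t+c,\ b),\qquad(t,\ t+c,\ c).
\end{equation}
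They belong to the barycentric subdivision of $\pos(t,a,b)$, and they meet earlier cones only along the rays of $a,b,c$.
We obtain an extension $\Delta_1$.
Enumerate all the paths as $(x_j,z_j,y_j)$, and note that $z_j=x_j+y_j$.
The equations $\lambda_{x_j}+\lambda_{y_j}=\lambda_{z_j}$ for the paths~\eqref{eq:paths} imply $\lambda_a+\lambda_b=\lambda_c$.
By Lemma~\ref{lem:add}, it remains to find pairwise disjoint convex domains $U_j\subset\Omega\setminus|\Delta_1|$ with $x_j,y_j\in\overline{U_j}$.

We use the following separation property \cite[Theorem~20.2]{Rockafellar}.
If $P$ and $Q$ are polyhedral cones and $\ri P$ misses $Q$, then some linear form is positive on $\ri P$ and non-positive on~$Q$.
Put $A_j=\pos(x_j,y_j)$.
We successively choose $3$-cones $C_j=\pos(x_j,y_j,z'_j)$ so that $C_j\setminus A_j$ misses the following obstacles: the cones of $\Delta_1$, the cones forming the complement of $\Omega$, and $C_1,\dots,C_{j-1}$.
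By separation, an obstacle that misses $\ri A_j$ is avoided when $z'_j$ is close to $z_j$.
Any other obstacle has dimension at most $3$, and together with $A_j$ it spans a subspace of dimension at most $4<n$.
It is avoided by choosing $z'_j$ outside this subspace.

Now $\ri C_i$ misses $C_j$ whenever $i\neq j$.
The difference of the two separating forms is positive on $\ri C_i$ and negative on $\ri C_j$.
Define $U_i$ as the intersection of the resulting open half-spaces containing $\ri C_i$ with those that separate $\ri C_i$ from the cones of $\Delta_1$ and from the cones forming the complement of~$\Omega$.
\end{proof}

A \emph{cell} is a pair $(R,\cA)$, where $R$ is the cone over a PL $(n-1)$-ball in an affine hyperplane of $\R^n$ missing the origin, and $\cA$ is a fan with support $\partial R$.
Let $\cB\supseteq\cA$ be a fan with support~$R$.
A \emph{filling} of $\cB$ is a map from its vertices to $\Z^n$ that fixes the vertices of $\cA$ and gives the vertices of a fan with underlying complex $K(\cB)$ and support~$R$.
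For example, the identity is a filling.

\begin{lemma}\label{lem:cell}
For every cell $(R,\cA)$, there is a fan $\cB\supseteq\cA$ with support $R$ such that
\begin{enumerate}
\item each cone of $\cB\setminus\cA$ has a vertex outside $\cA$, and some $n$-cone has no vertex in $\cA$;
\item the restriction to $\cB$ of any realization is $g\circ\tau$ for a unique $g\in\GL_n(\Z)$ and a unique filling~$\tau$;
\item there are finitely many fillings.
\end{enumerate}
The number of vertices of $\cB$ can be any sufficiently large integer.
\end{lemma}
\begin{proof}
Add to $\cA$ the cone on a basis $\beta$ lying in a convex subdomain of the interior of $R$.
Apply Lemma~\ref{lem:linear} to the rest of the interior, with $V$ the set of all present vertices, and call the extension~$\Delta$.
By Proposition~\ref{prop:known}(3) and (4), $\Delta$ lies in a complete non-singular fan.
The cones of this fan contained in $R$ cover~$R$, since $\partial R=|\cA|$.
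Blow up, one at a time, those cones outside $\cA$ whose vertices all lie in $\cA$.
None of them belongs to $\Delta$, so the resulting fan $\cB$ contains $\Delta$ and satisfies~(1).
By construction, no $n$-cone of $\Delta$ has a wall in $\cA$.
Blowing up an $n$-cone with such a wall adds one vertex and preserves both (1) and $\Delta$, and this can be repeated.

In a realization, $\lambda|_V$ is the restriction of a unique homomorphism $g$, which is invertible because $\lambda_\beta$ is a basis.
The interior of the ball $K(\cB)$ corresponds to a component of $\R^n\setminus g(\partial R)$.
This component contains $g(\beta)$, so it is the interior of $g(R)$.
This proves~(2).

Let $\ell$ be an integral linear form that is positive on $R\setminus\{0\}$.
Every filling $\tau$ satisfies
$$
\sum_{\sigma}\ \prod_{v\in\sigma}\frac1{\ell(\tau_v)}=n!\operatorname{vol}(R\cap\{\ell\leq1\}),
$$
where $\sigma$ runs over the facets of $K(\cB)$.
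A number has only finitely many expressions as a sum of a fixed number of unit fractions.
Hence the positive integers $\ell(\tau_v)$ are bounded, and (3) follows.
\end{proof}

We can now prescribe the wall numbers on any chosen set of walls, while leaving the other walls free.

\begin{proposition}\label{prop:walls}
Let $\mu$ be a fan-giving map over an $(n-1)$-sphere $L$.
Let $\cW$ be a set of walls, let $F_0\notin\cW$ be a wall, and let $w\in F_0$.
There is an integer $\kappa\neq0$ with the following property.
Let $\cY\subset\cX(L)$ consist of the classes of those $\lambda$ that have the same wall numbers as $\mu$ on $\cW\cup\{F_0\}$, except that $c_{F_0,w}(\lambda)=c_{F_0,w}(\mu)+\kappa$.
Then, for every sufficiently large $p$, there are an $(n-1)$-dimensional seed $K$ with Picard number $p$, a non-empty finite set $T$, and a bijection $\cY\times T\to\cX(K)$ such that
\begin{enumerate}
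\item for each $\tau\in T$, the vectors of the image of $(\lambda,\tau)$ are fixed integer linear combinations of those of $\lambda$;
\item each wall of $L$ outside $\cW\cup\{F_0\}$ is a wall of $K$, and its wall numbers change by a constant;
\item $K$ supports a characteristic map.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an integer $M\geq2$ such that $d_{F,v}=c_{F,v}(\mu)+2M>0$ for all $F$ and $v$, and put $\kappa=-2d_{F_0,w}$.
Subdivide each facet $\sigma$ of $L$ by a new vertex $b_\sigma$.
Then, for each wall $F\subset\sigma$, subdivide $F\cup\{b_\sigma\}$ by a new vertex $b_{\sigma,F}$.
The resulting sphere $L^+$ is the union of the \emph{cores}, which are the stars of the $b_\sigma$, and the \emph{lenses}, one for each wall $F=\sigma\cap\sigma'$ of $L$, with facets $F\cup\{b_{\sigma,F}\}$ and $F\cup\{b_{\sigma',F}\}$.
A fan-giving map $\lambda$ over $L$ determines a complete simplicial fan over~$L^+$, possibly singular, by
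\begin{equation}\label{eq:plus}
\lambda_{b_\sigma}=\sum_{v\in\sigma}\lambda_v,\qquad
\lambda_{b_{\sigma,F}}=\lambda_x+M\sum_{v\in F}\lambda_v\quad\text{for }\sigma=F\cup\{x\}.
\end{equation}
In this fan, the wall numbers of $F$ are $c_{F,v}(\lambda)+2M$.

We regard each core as a cell by applying \eqref{eq:plus} with $\lambda_\sigma$ the standard basis.
Its boundary cones are non-singular.
We regard the lens of each $F\in\cW$ as a cell by taking $F\cup\{b_{\sigma,F}\}$ as a basis and imposing
$$
b_{\sigma,F}+b_{\sigma',F}=\sum_{v\in F}d_{F,v}\,v.
$$
We do the same for $F_0$, with $d_{F_0,w}$ replaced by $-d_{F_0,w}$.
In each case the right side has a positive coefficient, so the vertices lie in an open half-space, as required of a cell.
Replace each of these cores and lenses by the ball $K(\cB)$ from Lemma~\ref{lem:cell}.
By part~(1) of that lemma, the result $K$ is a simplicial complex, hence a PL~sphere, and it has three disjoint facets.
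So $K$ is a seed, and its Picard number can be any large integer.
Let $T$ be the product of the sets of fillings.

Let $\lambda$ represent a class in $\cY$.
In the fan \eqref{eq:plus}, each replaced core or lens is the image of its cell under a unique $g\in\GL_n(\Z)$, which depends linearly on $\lambda$.
Inserting the images under these maps of a choice of fillings gives a complete non-singular fan over $K$.
Conversely, take a fan over~$K$.
By Lemma~\ref{lem:cell}(2), it determines a map $g$ and a filling for each cell.
Replacing each filled region by the image under $g$ of the original core or lens gives a complete simplicial fan over $L^+$.
It satisfies \eqref{eq:plus} because of the cores, so it subdivides a non-singular fan over~$L$.
The latter belongs to $\cY$ because of the lenses.
These constructions are mutually inverse, and (1) and (2) are clear.

For (3), apply \eqref{eq:plus} to $\mu$ and insert the identity fillings.
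For the lens of $F_0$, use the map $g$ that sends $w$ to $-\mu_w$ and every other boundary vertex $v$ to $\mu_v$.
This map exists by our choice of signs.
Keeping the value $\mu_w$ at $w$ changes only the sign of one vector in some bases, so we obtain a characteristic map over $K$.
\end{proof}

\section{Piecewise linear maps encoding polynomial equations}\label{sec:maps}
In this section, we fix a finite system of equations in unknowns $X_0,X_1,\dots$, each of the form
\begin{equation}\label{eq:system}
\text{(E)}\ \ X_k=X_i,\qquad\text{(A)}\ \ X_k=X_i+X_j,\qquad\text{(M)}\ \ X_j=X_i(X_k-X_j),
\end{equation}
with distinct indices in each equation.
We encode its integer solutions by homeomorphisms of~$\R^n$.

A map on $\R^n$ is \emph{piecewise linear} if it is linear on each cone of some complete fan.
Let $Z(f)$ be the set of points near which $f$ is not linear.
Given finitely many such maps, we use one fan for all of them.
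Then $Z(f)$ is the union of the walls across which the differential of $f$ jumps.
The jumps met in going around a cone of codimension two add up to zero.

A \emph{tent} is a function
$$
\phi=\max\bigl(0,\min(u_1,\dots,u_k)\bigr),\qquad k\geq2,
$$
where the $u_i$ are pairwise non-proportional integral linear forms, each defining a facet of the $n$-dimensional cone $P=\{u_1,\dots,u_k\geq0\}$.
We call $P$ the \emph{support} of $\phi$, the facets of $P$ the \emph{facets} of~$\phi$, and $\bigcap\ker u_i$ the \emph{axis}.
With $u_0=0$, the set $Z(\phi)$ is the union of the \emph{creases}, which are the $(n-1)$-dimensional cones of the form $P\cap\{u_i=u_j=\phi\}$.
For an integer vector $v$ in the axis, the \emph{shear} $x\mapsto x+\phi(x)v$ is a homeomorphism that preserves $\phi$ and $P$, and its linear pieces lie in $\GL_n(\Z)$.

Our linear forms will be introduced one at a time.
At each moment, let $D$ be the set of forms introduced so far together with their pairwise sums and differences.
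The next form is \emph{fresh} if it is not in the span of any three elements of~$D$.
A form of a tent is \emph{old} if, up to sign, it is a form of an earlier tent.
The forms vanishing on a line make up a space of dimension $n-1\geq4$, so any of them can be approximated in direction by fresh ones vanishing on that line.

\begin{lemma}\label{lem:peel}
Let $\phi$ be a tent whose axis is a line and whose forms are fresh, except for at most two old ones.
Let $Z$ be the union of the creases of all earlier tents.
Assume that the facets of $\phi$ with old forms lie in $Z$, and that the crease between two old forms, if there is one, either lies in $Z$ or meets $Z$ only in the axis.
If $f\colon\R^n\to\R^n$ is piecewise linear and $Z(f)\subset Z\cup Z(\phi)$, then $Z(f-\phi v)\subset Z$ for some $v\in\R^n$.
\end{lemma}
\begin{proof}
Call a wall fresh if it lies in a crease of $\phi$ involving a fresh form.
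Call a hyperplane old if it is the kernel of an element of $D$ as it was before $\phi$ was introduced.
No fresh wall lies in an old hyperplane, and every other wall in $Z\cup Z(\phi)$ does.
For each fresh wall $F$, there is a unique $v_F$ such that $f-\phi v_F$ has no jump across $F$.

Let $\rho$ be a cone of codimension two in a fresh wall.
Let $I$ be the set of those $u_i$, $i\geq0$, that agree with $\phi$ on $\rho$, and let $u$ be the last fresh form in $I$.
Differences of elements of $I$ lie in the plane $\rho^\perp$.
By freshness, any three or four of the $u_i$ are affinely independent, so $|I|\leq3$.
At most one old hyperplane contains $\rho$, since otherwise $u$ would be in the span of their two forms and another element of $I$.

If no old hyperplane contains $\rho$, then the walls of $Z\cup Z(\phi)$ around $\rho$ are two or three fresh walls.
The only linear relation among the jumps of $\phi$ across them is that their sum is zero.
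Hence their vectors $v_F$ agree.
Suppose instead that an old hyperplane $\ker\alpha$ contains $\rho$.
If $I=\{u,u',u''\}$, then freshness of $u$ implies that $u'-u''$ is proportional to $\alpha$, so neither $u'$ nor $u''$ is fresh.
Thus, whether $|I|$ is $2$ or $3$, exactly two fresh walls contain $\rho$.
On restricting all jumps to $\ker\alpha$, only these two walls contribute, and the two jumps of $\phi$ are non-zero and opposite.
Again the vectors $v_F$ agree.

The fresh walls are connected through cones of codimension two.
Indeed, they make up the boundaries of the convex cones $P\cap\{\phi=u\}$ with $u$ fresh.
Each such boundary is connected in this sense and contains the facet of $P$ given by $u$.
These facets are connected to each other by Balinski's theorem~\cite{Balinski} that the graph of an $m$-polytope is $m$-connected, applied to the polar of a cross-section of $P$ modulo its axis, for which $m=n-2\geq3$.
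So all $v_F$ equal one vector~$v$.

Outside $Z$, the map $f-\phi v$ can now have a jump only across the crease between two old forms.
If this crease meets $Z$ only in the axis, then the jump is constant along it and vanishes at its boundary.
\end{proof}

We now construct the tents.
Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis, and put $w=\epsilon_5$.
Two cones are \emph{apart} if their images in $\R^n/\R w$ meet only at $0$.
Let $Q$ be a polyhedral cone whose largest linear subspace is a line $\R e$.
A \emph{thin tent around $Q$} has the forms that we specify, together with fresh forms that vanish on $e$ and are positive on $Q\setminus\R e$.
The latter are chosen so that, modulo $\R e$, the support lies in as small a conical neighborhood of $Q$ as is needed.
Its axis is $\R e$.

\medskip\noindent\emph{Step 1: tents for the equations \textup{(M)}.}
For distinct rational points $\zeta$ of the unit circle, the half-planes
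$$
\{((t+s\sqrt{-1})\zeta,\ t)\mid t\in\R,\ s\geq0\}\subset\mathbb C\times\R=\R^3
$$
meet only at $0$.
Take one of them for each equation (M).
Thicken each to a dihedral cone $\{h\geq0,\ h'\geq0\}$ with the same boundary line, so that these cones still meet only at $0$.
View $h$ and $h'$ as forms in the first three coordinates of $\R^n$, and put $\omega=\max(0,\min(h,h'))$.
The supports of different tents $\omega$ meet in a subspace of codimension three.

We treat the equations (M) in turn, omitting the equation from the notation.
Let $e_1\in\Z^3\subset\Z^n$ be a primitive vector on the boundary line, and set
$$
e_2=e_1+\epsilon_4,\qquad e_3=e_1+e_2,\qquad e_4=e_3+w.
$$
These vectors and $w$ lie in the axis of $\omega$.
Choose a fresh form $\ell$ with $\ell(w)=0$ and $\ell(e_3)=1$.
Choose a point $q_1=q_2$ at which $h'=0<h$, and a point $q_3$ at which $h=\ell=0<h'$.
We write $\Pi_i=\R e_i+\R_{\geq0}q_i$.
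Then $\Pi_3$ is apart from $\Pi_1$ and $\Pi_2$, and all three are apart from the supports of the other tents~$\omega$.

Let $\psi^+$ and then $\psi^-$ be thin tents around $\R w+\pos(\pm e_3,q_3)$ with the specified forms $\pm\ell$.
We make their supports apart from $\Pi_1$, $\Pi_2$, and the supports of the other tents $\omega$, and we place the facet of $\psi^-$ on $\ker\ell$ inside that of $\psi^+$.
We scale their remaining forms to exceed $1$ at $\pm e_3$, respectively.
Choose $q_4\notin\spn(w,q_3)$ in $\{h=\ell=0\}$, close to $q_3$, and put $\Pi_4=\R e_4+\R_{\geq0}q_4$.
Then $\Pi_3\cap\Pi_4=\{0\}$, no $\Pi_i$ contains $\pm w$, and
$$
\psi^+-\psi^-=\ell\quad\text{near every non-zero point of }\Pi_3\cup\Pi_4.
$$
For $i=3,4$, let $\gamma_i$ be a thin tent around $\R w+\R_{\geq0}q_i$ with the old form $-h$.
Its facet on $\ker h$ lies in a facet of $\omega$, and its support is apart from the $\Pi_j$ with $j\neq i$ and from the supports of the other tents~$\omega$.

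\medskip\noindent\emph{Step 2: tents for the unknowns.}
For each $X_i$, choose a tent $\phi_i$ with axis $\R w$ and primitive fresh forms, whose support is apart from all earlier supports.
There is room for this because the earlier supports are thin.
\emph{Mark} a point in the relative interior of every facet of every $\phi_i$, and a point $o$ outside all supports.

\medskip\noindent\emph{Step 3: wires.}
For each equation (E), we join $\phi_i$ to $\phi_k$.
For each equation (A), we join both $\phi_i$ and $\phi_j$ to~$\phi_k$.
For each equation (M), we join $\psi^+$, $\gamma_3$, and $\gamma_4$ to $\phi_i$, $\phi_j$, and $\phi_k$, respectively.

To join $\phi$ to $\phi'$, take general points $y$ and $y'$ on facets of these tents given by fresh forms $u$ and~$u'$ other than~$\ell$.
No other tent built so far has a crease through them.
The two connections for an equation (A) use the same end $y'$.
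Change the signs of $u$ and $u'$ so that $u(y')>0$ and $u'(y)>0$, and put $Q=\R w+\pos(y,y')$.
In the projective space of $\R^n/\R w$, which has dimension at least~$3$, the line $yy'$ is a general line, or a general line through the shared end.
We can therefore arrange the following.
\begin{itemize}
\item The cones $Q$ are apart from all half-planes $\Pi_i$, miss the marked points, and are apart from each other except for shared ends.
\item Near the point of the segment $yy'$ where $u=u'$, the hyperplane $\{u=u'\}$ either misses the creases of Steps 1 and 2 or is contained in their union.
\end{itemize}
After choosing all $Q$, add for each a thin tent around $Q$ with the old forms $u$ and $u'$.
We call it a \emph{wire}.
Sufficiently thin wires satisfy the hypotheses of Lemma~\ref{lem:peel}.
Their supports are apart from all~$\Pi_i$, and miss the marked points and all ends but their own.

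\medskip\noindent\emph{Step 4: tents around the half-planes.}
For each equation (M), add thin tents $\chi_1,\chi_2,\chi_3,\chi_4$ around $\Pi_1,\Pi_2,\Pi_3,\Pi_4$, with the old forms $h',-h',h,h$, respectively.
The corresponding facets lie in facets of $\omega$.
We choose the support $P_i$ of $\chi_i$ so close to $\Pi_i$ that it misses $\pm w$, the marked points, the ends of the wires, and every point $q_j$ other than $q_i$, and so that
\begin{equation}\label{eq:lune}
\begin{gathered}
\text{on $P_i$, the tent $\omega$ is linear, $\psi^+-\psi^-=\ell$ if $i=3,4$, $\psi^\pm=0$ if $i=1,2$,}\\
\text{and all tents other than $\chi_i$, $\omega$, $\psi^\pm$ vanish.}
\end{gathered}
\end{equation}
Here we use that $\chi_1$ and $\chi_2$ lie on opposite sides of $\ker h'$, and that $\chi_i$ and $\gamma_i$ lie on opposite sides of $\ker h$.

\medskip
This completes the construction.
Let $Z$ be the union of all creases.
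The \emph{test points} are the points $q_i$ and the ends of the wires.
A piecewise linear homeomorphism $f$ of $\R^n$ is \emph{admissible} if its linear pieces lie in $\GL_n(\Z)$, it is the identity near $o$, and $Z(f)$ is a subset of $Z$ containing no test point.

\begin{proposition}\label{prop:maps}
There is a bijection $X\mapsto f_X$ from the integer solutions of the system~\eqref{eq:system} to the admissible maps.
It has the form $f_X=\id+\sum_\phi\phi\,v_\phi$, where $\phi$ runs over all tents, the entries of each $v_\phi$ are integer polynomials in $X$, and $v_{\phi_i}=X_iw$.
\end{proposition}
\begin{proof}
Let $f$ be admissible.
Apply Lemma~\ref{lem:peel} to the tents other than the $\omega$, in reverse order.
The remaining map has jumps only across the creases of the tents $\omega$.
As these tents meet each other in codimension three, the case without old hyperplanes in the proof of Lemma~\ref{lem:peel} applies to each of them.
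Since $f$ is the identity near $o$, we obtain
$$
f=\id+\sum_\phi\phi\,v_\phi\qquad\text{with }v_\phi\in\R^n.
$$
All linear pieces of $f$ have determinant $1$, because $f$ is an orientation-preserving homeomorphism.

The functions $\max(0,u)$ and $\max(0,-u)$ differ by a linear form.
Hence a map of the above form is linear near the test points if and only if the vectors of the tents meeting at each end of a wire add up to zero and, for each equation (M),
\begin{equation}\label{eq:tests}
v_{\psi^+}+v_{\psi^-}=0,\qquad
-v_\omega=v_{\chi_1}+v_{\chi_2}=v_{\chi_3}+v_{\gamma_3}=v_{\chi_4}+v_{\gamma_4}.
\end{equation}

For each form $u$ of $\phi_i$, the map $x\mapsto x+u(x)v_{\phi_i}$ is a piece of $f$ near a marked point.
Its determinant is $1+u(v_{\phi_i})$, so $v_{\phi_i}$ lies in the axis.
Write $v_{\phi_i}=X_iw$.
Then $X_i\in\Z$, since $u$ and $w$ are primitive.
The conditions at the ends of the wires determine the vectors of the wires and give the equations (E) and (A).
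For an equation (M), they give
$$
v_{\psi^+}=aw,\qquad v_{\gamma_3}=cw,\qquad v_{\gamma_4}=c'w,\qquad\text{where }(a,c,c')=(X_i,X_j,X_k).
$$

Let $1\leq m\leq4$.
By \eqref{eq:lune} and \eqref{eq:tests}, on $P_m$ we have $f=A_m+\chi_mv_{\chi_m}$, where $A_m$ is linear and
$$
A_me_m=e_m\quad(m=1,2),\qquad A_me_m=e_m+aw\quad(m=3,4).
$$
No other crease passes through a general point of a facet of $\chi_m$ with a fresh form.
Thus $A_m$ is the piece of $f$ just outside such a point, and $\det A_m=1$.
The determinants of the pieces inside $P_m$ now give $u(A_m^{-1}v_{\chi_m})=0$ for all forms $u$ of $\chi_m$.
So $v_{\chi_m}=b_mA_me_m$ for some $b_m\in\R$, and \eqref{eq:tests} becomes
$$
-v_\omega=b_1e_1+b_2e_2=b_3(e_1+e_2+aw)+cw=b_4\bigl(e_1+e_2+(a+1)w\bigr)+c'w.
$$
Since $e_1,e_2,w$ are linearly independent, all $b_m$ equal one number $b$, and
$$
c=-ab,\qquad c'=-(a+1)b.
$$
Equivalently, $b=c-c'$ and $c=a(c'-c)$.
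The last equation is (M).
Therefore $X$ is an integer solution, and every $v_\phi$ is given by fixed integer polynomials in $X$.

Conversely, let $X$ be an integer solution, and define the $v_\phi$ and $f_X$ by these polynomials.
Then $Z(f_X)\subset Z$ contains no test point, and $f_X$ is the identity near $o$.
Let $f_1$ be the composition of the shears $x\mapsto x+\chi_m(x)be_m$ over all $m$ and all equations (M).
Let $f_2$ be the composition of the shears $x\mapsto x+\phi(x)v_\phi$ over all tents with axis $\R w$.
Let $f_3$ be the composition of the shears $x\mapsto x-\omega(x)be_3$.
The map $f_1$ moves a point $x\in P_m$ by $\chi_m(x)be_m$ within $P_m$.
By \eqref{eq:lune}, this changes its displacement under $f_2$ by $\chi_m(x)abw$ if $m=3,4$, and not at all if $m=1,2$.
Neither $f_1$ nor $f_2$ changes the value of any $\omega$.
Hence $f_X=f_3\circ f_2\circ f_1$, so $f_X$ is admissible.
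Finally, $X$ is recovered from $f_X$ near the marked points.
\end{proof}

\section{Complete non-singular fans over seeds with large Picard number}\label{sec:main}
We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $n\geq5$, and let $S\subset\Z^d$ be the set of integer solutions of a finite system of polynomial equations in $\xi=(\xi_1,\dots,\xi_d)$ with integer coefficients.
For every sufficiently large $p$, there are an $(n-1)$-dimensional seed $K$ with Picard number $p$, a non-empty finite set $T$, and $n\times(n+p)$ matrices $\Lambda_\tau(\xi)$, $\tau\in T$, with entries in $\Z[\xi]$, such that the following hold.
\begin{enumerate}
\item The assignment $(\xi,\tau)\mapsto\Lambda_\tau(\xi)$ induces a bijection $S\times T\to\cX(K)$.
\item There are walls $F_1,\dots,F_d$ of $K$ with a common vertex $w$ such that each $c_{F_i,w}(\Lambda_\tau(\xi))-\xi_i$ is constant on $S\times T$.
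\item $K$ supports a characteristic map, even if $S$ is empty.
\end{enumerate}
One such $K$ can be computed from $n$ and the system.
\end{theorem}
\begin{proof}
Put $X_i=\xi_i$ for $1\leq i\leq d$, and reserve an unknown $X_0$.
After moving negative terms to the other side and introducing unknowns for intermediate results, the system involves only equalities, sums, products, and the constants $0$ and $1$.
A variable $Y$ is made equal to $0$ by $Y=Y+Y$.
It is made equal to $1$ by $X_0=YX_0$, provided that $X_0\neq0$.
A product $X_j=X_iX_l$ is expressed by $X_k=X_j+X_l$ and $X_j=X_i(X_k-X_j)$, with a new unknown $X_k$.
Repeated indices are removed by making copies with equations (E).
We obtain a system of the form \eqref{eq:system} such that, for every $\kappa\neq0$, its integer solutions with $X_0=\kappa$ project bijectively onto $S$, and the inverse is given by integer polynomials.

Carry out the construction of Section~\ref{sec:maps} for this system.
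By Proposition~\ref{prop:known}(3), there is a complete non-singular fan $\Sigma$ that has $w$ as a vertex and on whose cones all tents are linear.
Let $L=K(\Sigma)$, and let $\mu_v=v$.
Let $\cW$ be the set of walls that are not contained in $Z$ or that contain a test point.

The fan-giving maps over $L$ are exactly the maps $\lambda_v=f(v)$, where $f$ is a homeomorphism of~$\R^n$ that agrees with an element of $\GL_n(\Z)$ on each cone of $\Sigma$.
A wall has the same wall numbers for $\lambda$ and $\mu$ if and only if $f$ has no jump across it.
Thus each class in $\cX(L)$ that has the wall numbers of $\mu$ on $\cW$ is represented by exactly one admissible map, and every admissible map arises.
By Proposition~\ref{prop:maps}, these classes correspond to the integer solutions $X$.

For $0\leq i\leq d$, take a general point $y$ of a facet of $\phi_i$ near its marked point.
For all large $s$, the point $y+sw$ lies in the relative interior of a single wall $F_i$, which therefore has $w$ as a vertex.
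All other tents vanish near $y+sw$, since each is either invariant under translation by $w$ or has a support missing~$w$.
A wall in $Z$ through a test point lies in creases of at least two tents, so $F_i\notin\cW$.
On the two maximal cones containing $F_i$, the map $f_X$ is the sum of a linear map and $X_i\max(0,u)w$, where $u$ is a primitive form vanishing on $F_i$.
Moreover, $f_X(w)=w$.
Hence the corresponding $\lambda$ satisfies
$$
c_{F_i,w}(\lambda)=c_{F_i,w}(\mu)+X_i,
$$
and the other wall numbers of $F_i$ are those of $\mu$.

Now apply Proposition~\ref{prop:walls} to $\mu$, $\cW$, $F_0$, and $w$.
Its set $\cY$ corresponds to the solutions with $X_0=\kappa$, and hence to $S$.
This proves (1), (2), and (3).

The sphere $K$ is built from finitely many integer vectors, linear forms, and rational cones.
The conditions imposed on them are decidable: they concern intersections of given polyhedra, determinants, congruences, and consequences of finitely many given linear relations.
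In particular, the forcing properties need no separate test, since they follow from the presence of the explicit subfans of Section~\ref{sec:force}.
We have shown that suitable data exist, so an exhaustive search finds them.
\end{proof}

\section{Applications}
\subsection{Recognition of fanlike spheres}
We use the theorem of Davis, Putnam, Robinson, and Matiyasevich~\cite{Matiyasevich}: every recursively enumerable subset of $\Z$ is the projection to one coordinate of the integer zero set of an integer polynomial.
In particular, the halting problem reduces to the solvability of polynomial equations in integers.

\begin{proposition}\label{prop:undecidable}
For each fixed $n\geq5$, deciding whether an $(n-1)$-dimensional PL~sphere is fanlike is equivalent to the halting problem.
This remains true for seeds that support a characteristic map.
\end{proposition}
\begin{proof}
One can list all complete non-singular fans, so the fanlike spheres are recursively enumerable.
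Conversely, the seed in Theorem~\ref{thm:main} is fanlike if and only if $S\neq\varnothing$.
\end{proof}

Following \cite{CJV2}, call a sphere \emph{minimally non-fanlike} if it supports a characteristic map and is not fanlike, while all of its vertex links are fanlike.
Such spheres are seeds~\cite{CJV2}, so there are finitely many for each Picard number~\cite{CP2}.
They are the forbidden links mentioned in the introduction.

\begin{proposition}\label{prop:lists}
No algorithm computes from $p$ the number of fanlike seeds with Picard number~$p$.
No algorithm computes from $p$ the list of minimally non-fanlike seeds with Picard number at most~$p$.
Both statements remain true if only spheres of dimension at most $4$ are considered.
\end{proposition}
\begin{proof}
Let $K$ be a $4$-dimensional seed with Picard number $p$ that supports a characteristic map.
Given the first number, we could list complete non-singular fans until that many non-isomorphic seeds of the relevant kind have appeared, and then check whether $K$ is among them.
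Given the second list, we could compare it with the links of all faces of $K$, including the empty face.
Indeed, links of a fanlike sphere are fanlike, while if $K$ is not fanlike, then a maximal face with a non-fanlike link has a minimally non-fanlike link, of Picard number at most~$p$.
Either procedure would contradict Proposition~\ref{prop:undecidable}.
\end{proof}

\subsection{Families of toric manifolds with a fixed Picard number}
The preceding statements let $p$ vary.
The description of the fans in \cite{CJV2} fails to extend even to a single large value of $p$, and even if polynomial entries are allowed in place of affine-linear ones.
By a \emph{polynomial family} over $K$, we mean a matrix with entries in $\mathbb Q[t_1,\dots,t_k]$ that is fan-giving over $K$ for all non-negative integers $t_1,\dots,t_k$.

\begin{proposition}\label{prop:Pell}
For each $n\geq5$ and every sufficiently large $p$, there is an $(n-1)$-dimensional seed $K$ with Picard number $p$ such that $\cX(K)$ is infinite, but every polynomial family over $K$ contains only finitely many classes.
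\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:main} to the Pell equation $\xi_1^2-2\xi_2^2=1$, which has infinitely many solutions.
In a polynomial family, the determinant of each facet is a polynomial with values $\pm1$, so it is constant.
By Cramer's rule the wall numbers are polynomials in $t$, and hence so are $\xi_1$ and~$\xi_2$.
The identity $(\xi_1-\sqrt2\xi_2)(\xi_1+\sqrt2\xi_2)=1$ shows that they are constant.
Thus the family contains at most $|T|$ classes.
\end{proof}

Since $K$ has finitely many automorphisms, the same conclusion holds for isomorphism classes of fans.

\begin{proposition}\label{prop:re}
Let $n\geq5$, and let $E\subset\Z$ be recursively enumerable.
For every sufficiently large~$p$, there are an $(n-1)$-dimensional seed $K$ with Picard number $p$, a wall $F$, and a vertex $w\in F$ such that $\{c_{F,w}(\lambda)\mid\lambda\in\cX(K)\}$ is a translate of $E$.
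In particular, over one fixed seed, it can be undecidable whether a given integer occurs as this wall number.
\end{proposition}
\begin{proof}
Write $E$ as the projection to the first coordinate of the integer zero set of a polynomial, and apply Theorem~\ref{thm:main}(2).
\end{proof}

We have not estimated the Picard numbers that occur in these constructions.
The hypothesis $n\geq5$ is used in both Sections~\ref{sec:force} and~\ref{sec:maps}, and we do not know whether it can be weakened; for results on $n=3$, see Suyama~\cite{Suyama}.

\begin{question}
Does Theorem~\ref{thm:main} hold for $n=4$?
What is the smallest Picard number for which the fans over some seed are not covered by finitely many polynomial families?
\end{question}

By \cite{CJV2}, this Picard number is at least $5$, and by Proposition~\ref{prop:Pell}, it is finite.

\end{document}
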